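# Braid group actions on Hernandez–Leclerc categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $U_q'(\mathfrak g)$ be a quantum affine algebra of arbitrary type and let $\mathscr C_{\mathfrak g}^0$ be its Hernandez–Leclerc category. The blocks of $\mathscr C^0_{\mathfrak g}$ are indexed by a simply-laced root lattice. We prove that the braid group of this root system acts on $\mathscr C^0_{\mathfrak g}$ by exact monoidal autoequivalences, as conjectured by Kashiwara, Kim, Oh and Park. More generally, any two complete duality data with the same Cartan matrix are related by such an autoequivalence. In particular, blocks in one Weyl group orbit are equivalent.

## Introduction

Let $U_q'(\mathfrak g)$ be a quantum affine algebra and let $\mathscr C^0_{\mathfrak g}$ be the rigid monoidal category of finite-dimensional modules introduced in [HL10]. In [KKOP22], Kashiwara, Kim, Oh and Park extracted from the scalar factors of universal R-matrices a root system of simply-laced finite type $\mathfrak g_{\rm fin}$. They proved that its root lattice $\mathcal W_0$ indexes the blocks of $\mathscr C^0_{\mathfrak g}$. That paper does not ask whether the Weyl group comes from symmetries of the category.

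Such symmetries are known after decategorification. The braid group of $\mathfrak g_{\rm fin}$ acts on the quantum Grothendieck ring ([KKOP21], [JLO23], [KKOP24c]) and on the extended crystal ([Park23]). The related isomorphisms of [FHOO22], [FHOO23] respect the $(q,t)$-characters of simple modules. It was conjectured in [KKOP21] that the action lifts to the monoidal category $\mathscr C^0_{\mathfrak g}$.

In type $A^{(1)}_{N-1}$, functors were constructed in [KKOP21] on an auxiliary category $\mathcal T_N$, a localization of a category of quiver Hecke modules. Reflection functors between proper subcategories of quiver Hecke modules are also available ([Kato20]). As far as we know, the conjecture for $\mathscr C^0_{\mathfrak g}$ itself has remained open. The functors cannot come from automorphisms of $U_q'(\mathfrak g)$, since already in type $A_2^{(1)}$ they change dimensions.

This paper has three results, valid in all untwisted and twisted types.

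1. Every module is a quotient of a direct sum of tensor products of truncated affinizations of simple modules (Theorem 2.3).
2. Any two complete duality data with the same Cartan matrix are related by an exact monoidal autoequivalence (Theorem 4.4).
3. The braid group of $\mathfrak g_{\rm fin}$ acts by such autoequivalences (Theorem 4.7).

We state the last result precisely. Let $\mathscr D$ be the right dual and let $M\nabla N$ be the head of $M\otimes N$.

**Main Theorem.** *Let $\{L_i\}_{i\in J}$ be a complete duality datum of $\mathscr C^0_{\mathfrak g}$ with Cartan matrix $(c_{ij})$. There are exact monoidal autoequivalences $T_i$ $(i\in J)$ of $\mathscr C^0_{\mathfrak g}$ such that*
$$
T_i(\mathscr D^kL_j)\simeq\begin{cases}\mathscr D^{k+1}L_i& j=i,\\ \mathscr D^k(L_i\nabla L_j)& c_{ij}=-1,\\ \mathscr D^kL_j& c_{ij}=0.\end{cases}
$$
*They satisfy the braid relations up to isomorphism of monoidal functors, and $T_i$ maps the block indexed by $\alpha\in\mathcal W_0$ onto the block indexed by $s_i\alpha$.*

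These are the formulas defining the braid symmetries on generators. We do not address higher coherence of the isomorphisms in the braid relations.

The main tool is the idea behind the block decomposition of [KKOP22]: test a module against an affinization $X_z$ and examine the scalar factor of the R-matrix. We use it twice.

First, the non-rational part of this factor depends only on classes in $\mathcal W_0$. Dividing it out gives a symmetric meromorphic braiding. We show that its pole orders determine all homomorphisms between tensor products of affinizations of the modules $\mathscr D^kL_i$.

Second, in [KKOP22] an extension splits when the ratio of two scalar factors is not rational. We show, for simple modules commuting with $X$, that if the ratio is rational with a zero or pole at $z=1$, then the extension splits after tensoring with $X$.

We borrow three other ideas. Working with affinizations and renormalized R-matrices goes back to [KKK18]. Comparing lattices in codimension one is the method of [AJS94]. Extending a functor from a subcategory of which every object is a quotient is the method of abelian envelopes ([EHS20], [CEOP23]).

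Section 1 collects the results we quote. Section 2 proves the quotient theorem. Section 3 constructs the braiding and states a theorem on coinvariants. Section 4 constructs the functors and proves the braid relations. Section 5 proves the theorem on coinvariants.

## 1. Preliminaries

**Convention.** All functors are linear over the base field. For a non-zero Laurent series $f(t)$ with values in a vector space, $\operatorname{ord}f$ is the lowest exponent occurring. Section numbers of [KKOP22] refer to the arXiv version.

### 1.1. Quantum affine algebras

Let $q$ be an indeterminate and $\mathbf k$ the algebraic closure of $\mathbb C(q)$. Put $U=U_q'(\mathfrak g)$ and $\mathscr C=\mathscr C^0_{\mathfrak g}$. We refer to [KKOP22, §1] for definitions. The Grothendieck ring of $\mathscr C$ is a commutative domain. The right dual comes with maps
$$\mathrm{ev}\colon M\otimes\mathscr DM\to\mathbf 1,\qquad \mathrm{coev}\colon\mathbf 1\to\mathscr DM\otimes M.$$

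Let $M_z$ be the affinization of $M$. Substituting $z=e^u$ gives a module $M[[u]]$ over $U\otimes\mathbf k[[u]]$. We set
$$M^{(n)}=M[[u]]/u^nM[[u]]\in\mathscr C.$$

A simple module $L$ is *real* if $L\otimes L$ is simple. If $L$ is real and $M$ is simple, then $L\otimes M$ and $M\otimes L$ have simple heads, and $L\nabla M$ is the image of the R-matrix $L\otimes M\to M\otimes L$. Moreover ([KKKO15]),
$$(L\nabla M)\nabla\mathscr DL\simeq M\simeq L\nabla(M\nabla\mathscr DL).\tag{1.1}$$
If $N$ is simple and $\iota\colon Y\to N\otimes Z$ and $p\colon X\otimes N\to Y'$ are non-zero, then $(p\otimes1)(1\otimes\iota)\neq0$ ([KKKO15, §3]).

### 1.2. R-matrices and the root lattice

We recall facts from [KKOP20] and [KKOP22, §§1–2]. The universal R-matrix $R^{\rm univ}_{M,N_z}$ is an isomorphism $M\otimes N_z\to N_z\otimes M$ over $\mathbf k((z))$. It is natural, multiplicative in each argument, and satisfies the Yang–Baxter equation.

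There is a group $\mathbf k(z)^\times\subset\mathcal G\subset\mathbf k((z))^\times$ with homomorphisms $\mathrm{Deg},\mathrm{Deg}^\infty\colon\mathcal G\to\mathbb Z$. An element $f\in\mathcal G$ is rational if and only if $\mathrm{Deg}^\infty f(az)=0$ for all $a\in\mathbf k^\times$. In that case $\mathrm{Deg}f$ is twice its order at $z=1$.

For simple $M,N$ there is $c_{M,N}\in\mathcal G$ such that $R^{\rm ren}_{M,N}=c_{M,N}R^{\rm univ}_{M,N_z}$ is a Laurent polynomial in $z$ that vanishes at no point. Put
$$\Lambda(M,N)=\mathrm{Deg}\,c_{M,N},\qquad\Lambda^\infty(M,N)=\mathrm{Deg}^\infty c_{M,N},\qquad\mathfrak d(M,N)=\tfrac12\bigl(\Lambda(M,N)+\Lambda(N,M)\bigr).$$
These integers are unchanged when $\mathscr D$ is applied to both arguments, and
$$\Lambda(M,N)=\sum_{k\ge0}(-1)^k\mathfrak d(M,\mathscr D^kN)-\sum_{k<0}(-1)^k\mathfrak d(M,\mathscr D^kN),\qquad\Lambda^\infty(M,N)=\sum_k(-1)^k\mathfrak d(M,\mathscr D^kN).\tag{1.2}$$

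The integer $\mathfrak d(M,N)\ge 0$ is the order at $z=1$ of the scalar $R^{\rm ren}_{N,M}(z^{-1})R^{\rm ren}_{M,N}(z)$. If $M$ is real, it vanishes exactly when $M\otimes N$ is simple. For a simple subquotient $S$ of $M\otimes M'$ we have $\mathfrak d(S,N)\le\mathfrak d(M,N)+\mathfrak d(M',N)$.

**Theorem 1.1** ([KKOP22, §§3–4]). *Each simple module $M\in\mathscr C$ has a weight $\operatorname{wt}M$ in the root lattice $\mathcal W_0$ of $\mathfrak g_{\rm fin}$, with the following properties.*

1. *The weight of a simple subquotient of $M\otimes N$ is $\operatorname{wt}M+\operatorname{wt}N$, and $(\operatorname{wt}M,\operatorname{wt}N)=-\Lambda^\infty(M,N)$.*
2. *The class of $c_{M,N}$ in $\mathcal G/\mathbf k(z)^\times$ is a bimultiplicative function of $(\operatorname{wt}M,\operatorname{wt}N)$.*
3. *The blocks of $\mathscr C$ are the subcategories $\mathscr C_\alpha$ $(\alpha\in\mathcal W_0)$ of modules all of whose composition factors have weight $\alpha$.*
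4. *For $G\in\mathscr C$ and $X$ simple, $\operatorname{End}_{U\otimes\mathbf k[z^{\pm1}]}(G\otimes X_z)=\mathbf k[z^{\pm1}]\otimes\operatorname{End}_U(G)$.*

The weight is denoted $\mathsf E(M)$ in [KKOP22]. Part (2) follows from the rationality criterion above, because $\mathrm{Deg}^\infty c_{M,N}(az)=-(\mathsf E(M),\mathsf E(N_a))$ and $\mathsf E(N_a)$ is a translate of $\mathsf E(N)$.

### 1.3. Duality data

Let $(c_{ij})_{i,j\in J}$ be the Cartan matrix of $\mathfrak g_{\rm fin}$. A *strong duality datum* is a family $\mathbb L=\{L_i\}_{i\in J}$ of real simple modules such that
$$\mathfrak d(L_i,\mathscr D^kL_i)=\delta_{k,1}+\delta_{k,-1},\qquad\mathfrak d(L_i,\mathscr D^kL_j)=-\delta_{k,0}\,c_{ij}\quad(i\ne j).\tag{1.3}$$
Complete duality data are defined in [KKOP24a, §6], where they are shown to exist in every type. They are strong, and the only further property we use is this:

> **(C)** Every simple module in $\mathscr C$ is a quotient of a tensor product of modules $\mathscr D^kL_i$.

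By (1.2) and (C), the weights $\alpha_i=\operatorname{wt}L_i$ form a basis of $\mathcal W_0$ with $(\alpha_i,\alpha_j)=c_{ij}$.

The *reflection* $\mathscr S_i\mathbb L$ replaces $L_i$ by $\mathscr DL_i$, replaces $L_j$ by $L_i\nabla L_j$ when $c_{ij}=-1$, and keeps the other modules. It is again a complete duality datum with the same Cartan matrix ([KKOP24a, §§5–6]).

We also use the following case of the theory of normal sequences ([KKOP20, §4]). If $L,M,N$ are real simple and $\mathfrak d(L,\mathscr D^kN)=0$ for all $k$, then $L\otimes M\otimes N$ has a simple head.

### 1.4. Monoidal seeds and extremal weight modules

The next statement is the monoidal categorification theorem of [KKOP24b] for a sufficiently large finite interval, combined with the Laurent phenomenon.

**Theorem 1.2.** *Given finitely many modules in $\mathscr C$, there are real simple modules $X_1,\dots,X_N$ and an integer matrix $(b_{lk})$ with $N$ rows and $N'\ge N-|J|$ columns such that:*

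1. *the monomials $X^{\mathbf n}=X_1^{\otimes n_1}\otimes\dots\otimes X_N^{\otimes n_N}$ are simple and pairwise non-isomorphic;*
2. *the classes of the given modules are Laurent polynomials in the $[X_l]$;*
3. *$\sum_l\Lambda(X_j,X_l)b_{lk}=-2\delta_{jk}$ and $\sum_lb_{lk}\operatorname{wt}X_l=0$.*

On monomials, $\Lambda$ is skew-symmetric and bilinear in the exponents.

Let $V(\varpi_i)$ be a fundamental module. Let $\mathbb V_i\subset V(\varpi_i)_z$ be the $U$-submodule generated by its dominant extremal vector. For a suitable $m_i\geq1$, it is free over $\mathbf k[z^{\pm m_i}]$, and extension of scalars to $\mathbf k[z^{\pm1}]$ recovers $V(\varpi_i)_z$.

For $\lambda=\varpi_{i_1}+\dots+\varpi_{i_n}$, put $\mathbb V=\mathbb V_{i_1}\otimes\dots\otimes\mathbb V_{i_n}$. This is a free module over $R=\mathbf k[z_p^{\pm m_{i_p}}\mid 1\le p\le n]$. Let $A\subset R$ be the invariants under permutations of variables with equal $i_p$. Let $\mathsf v$ be the product of the dominant extremal vectors, and put $W=U\mathsf v$.

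**Theorem 1.3** ([Kas02, §5], [BN04, §4]). *We have $W_\lambda=A\mathsf v$. Let $M=Um$ be finite-dimensional, with $m$ of weight $\lambda$ and all weights of $M$ in the convex hull of the Weyl group orbit of $\lambda$. Then there is a surjection $W\to M$ sending $\mathsf v$ to $m$.*

## 2. Quotients of tensor products

Let $\mathcal Q$ be the class of quotients of finite direct sums of modules $S_1^{(n_1)}\otimes\dots\otimes S_r^{(n_r)}$ with $S_p\in\mathscr C$ simple. It is closed under sums, tensor products and quotients.

**Lemma 2.1.** *Let $X,S,S'$ be simple modules such that $S\otimes X$ and $S'\otimes X$ are simple and $\Lambda(S,X)\ne\Lambda(S',X)$. Then any exact sequence $0\to S'\to G\to S\to0$ splits after applying one of the functors $X\otimes-$ and $-\otimes X$.*

*Proof.* We may assume that the sequence does not split. Since $S\not\simeq S'$, we have $\operatorname{End}(G)=\mathbf k$. By Theorem 1.1(4), the homomorphisms $G\otimes X_z\to X_z\otimes G$ over $\mathbf k((z))$ form a line. This line is defined over $\mathbf k(z)$, so some non-zero multiple $\rho(z)$ of $R^{\rm univ}_{G,X_z}$ is rational.

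On $S$ and $S'$, the map $\rho$ induces rational multiples of $R^{\rm ren}_{S,X}$ and $R^{\rm ren}_{S',X}$. The latter two maps are invertible at $z=1$. If $e$ and $e'$ are the orders of the multiples at $z=1$, then
$$e'-e=\tfrac12\bigl(\Lambda(S,X)-\Lambda(S',X)\bigr)\neq0.$$

Suppose $e'>e$, and rescale $\rho$ so that $e=0$. If $\rho$ had a pole at $z=1$, its leading coefficient would induce a non-zero map $S\otimes X\to X\otimes S'$. This is impossible, since these are non-isomorphic simple modules.

Thus $\rho(1)$ is defined. It kills $S'\otimes X$ and induces an isomorphism $S\otimes X\to X\otimes S$. It therefore gives a section of $X\otimes G\to X\otimes S$.

If $e'<e$, the same argument applied to $\rho^{-1}$ splits $G\otimes X\to S\otimes X$. ∎

Call a module *isotypic* if all its composition factors are isomorphic.

**Lemma 2.2.** *Every isotypic module $M\in\mathscr C$ belongs to $\mathcal Q$.*

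*Proof.* Let $S$ be the composition factor and $\lambda$ its dominant extremal weight. Then $S$ is the head of a product $V_1\otimes\dots\otimes V_n$ of fundamental modules $V_p=V(\varpi_{i_p})_{a_p}\in\mathscr C$. We order the factors so that the product is generated by its vector of weight $\lambda$ ([KKOP22, §1.2]). Use this order in Theorem 1.3, and let $\mathfrak n\subset A$ be the maximal ideal given by $(a_p)$.

The module $M$ is generated by $M_\lambda$, so we may assume $M=W/N$. Put $\mathfrak a=\{f\in A\mid f\mathsf v\in N\}$. Since $A\mathsf v\subset U\mathsf v$ and $A$ commutes with $U$, this is an ideal of finite codimension, and $\mathfrak aW\subset N$.

Let $\mathfrak n'\supset\mathfrak a$ be a maximal ideal. Then $M$ and $W/\mathfrak n'W$ have a common non-zero quotient. The unique simple quotient of $W/\mathfrak n'W$ is the simple module whose spectral parameters are given by $\mathfrak n'$. It must be $S$, so $\mathfrak n'=\mathfrak n$. Hence $M$ is a quotient of $W/\mathfrak n^sW$ for some $s$.

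Let $O=\mathbf k[[u_1,\dots,u_n]]$ be the completion of $R$ at $(a_p)$. It is finite and free over the completion of $A$ at $\mathfrak n$. Consider
$$W\otimes_AO\longrightarrow\mathbb V\otimes_RO=V_1[[u_1]]\,\widehat\otimes\cdots\widehat\otimes\,V_n[[u_n]].$$
This map is surjective by Nakayama's lemma.

Its source embeds in $\mathbb V\otimes_AO$, so it is torsion-free. Over the fraction field of $O$, the module $\mathbb V\otimes_AO$ is a direct sum of generic tensor products of fundamental modules. These are simple with non-zero $\lambda$-weight space. The source has a one-dimensional $\lambda$-weight space over this field, so it is simple there. Hence the map is also injective.

It follows that $W/\mathfrak n^sW$ is a quotient of $V_1^{(s')}\otimes\dots\otimes V_n^{(s')}$ for large $s'$. ∎

**Theorem 2.3.** *Every module in $\mathscr C$ belongs to $\mathcal Q$.*

*Proof.* Let $M\in\mathscr C$. If $X,X'$ are simple, then $M$ is a quotient of
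$$\mathscr D^{-1}X\otimes(X\otimes M\otimes X')\otimes\mathscr DX'.$$
So we are free to tensor $M$ on both sides by simple modules.

Apply Theorem 1.2 to $M$ and the modules $L_i$ of a complete duality datum. After tensoring by a monomial, all composition factors of $M$ are monomials. Further tensoring by monomials preserves this property and the length, and keeps non-isomorphic factors non-isomorphic.

We first show that an extension between distinct monomials $X^{\mathbf n}$ and $X^{\mathbf n'}$ splits after such tensoring. By Theorem 1.1(3), we may assume that they have the same weight. The map
$$\mathbb Q^N\to\mathbb Q\otimes\mathcal W_0,\qquad \mathbf n\mapsto\sum_l n_l\operatorname{wt}X_l$$
is surjective, since its image contains every $\alpha_i$. Its kernel therefore has dimension $N-|J|\le N'$. By Theorem 1.2(3), the columns of $(b_{lk})$ are independent and lie in this kernel, so they span it. Thus $\mathbf n-\mathbf n'$ is a non-zero combination of the columns. By Theorem 1.2(3) again, $\Lambda(X^{\mathbf n},X_j)\ne\Lambda(X^{\mathbf n'},X_j)$ for some $j$, and Lemma 2.1 applies.

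Next let $S'$ be a monomial, and let $P$ be a module whose composition factors are monomials other than $S'$. Every class $\xi\in\operatorname{Ext}^1(P,S')$ is killed by tensoring with monomials. Indeed, we first kill its restriction to a simple submodule $S\subset P$. The class then comes from $P/S$, and induction on the length of $P$ applies.

Finally we show, by induction on length, that $M$ becomes a direct sum of isotypic modules. Choose a simple submodule $S'\subset M$. After tensoring, $M/S'=P\oplus P'$, where $P$ is a sum of isotypic modules of types other than $S'$ and $P'$ is isotypic of type $S'$. After further tensoring, the extension splits over $P$, which gives the claim. Lemma 2.2 finishes the proof. ∎

## 3. Braidings associated with $\mathscr C$

### 3.1. Frames

Since $\mathcal W_0$ is free, the function in Theorem 1.1(2) lifts to a bimultiplicative map $f\colon\mathcal W_0\times\mathcal W_0\to\mathcal G$. Let $X,Y$ be tensor products of simple modules, of weights $\alpha,\beta$. Then $f(\alpha,\beta)R^{\rm univ}_{X,Y_z}$ is rational in $z$.

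**Definition 3.1.** A *braiding* is a family
$$\sigma_{X,Y}(t)=b(\alpha,\beta)\cdot\bigl[f(\alpha,\beta)R^{\rm univ}_{X,Y_z}\bigr]_{z=e^{-t}},$$
where $b\colon\mathcal W_0\times\mathcal W_0\to\mathbf k((t))^\times$ is bimultiplicative. It is *symmetric* if $\sigma_{Y,X}(-t)\sigma_{X,Y}(t)=1$ for all $X,Y$.

After inverting $u-v$, the map $\sigma_{X,Y}(u-v)$ is an isomorphism $X[[u]]\widehat\otimes Y[[v]]\to Y[[v]]\widehat\otimes X[[u]]$. A braiding is natural and multiplicative, and satisfies the Yang–Baxter equation. For simple $X,Y$ we have
$$2\operatorname{ord}\sigma_{X,Y}=\omega_\sigma(\alpha,\beta)-\Lambda(X,Y),\tag{3.1}$$
where $\omega_\sigma=2\operatorname{ord}b+\mathrm{Deg}f$ is bilinear.

Fix once and for all integers $e_{ij}$ with $e_{ii}=1$, with $e_{ij}\in\{0,-1\}$ for $i\ne j$, and with $e_{ij}+e_{ji}=c_{ij}$. A complete duality datum then defines a bilinear form on $\mathcal W_0$ by $\langle\alpha_i,\alpha_j\rangle=e_{ij}$.

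**Definition 3.2.** A *frame* is a pair $\mathcal F=(\mathbb L,\sigma)$ of a complete duality datum and a symmetric braiding such that
$$\sigma_{L_i,L_i}(t)=\mathrm{id}+O(t),\qquad\operatorname{ord}\sigma_{L_i,L_j}=e_{ij}\quad(i\neq j).$$

**Lemma 3.3.** *Every complete duality datum is part of a frame.*

*Proof.* The values $b(\alpha_i,\alpha_j)$ can be chosen freely. By Theorem 1.1(4), we can therefore take $\sigma_{L_i,L_j}$ to be any non-zero intertwiner over $\mathbf k((t))$.

For $i=j$, take the R-matrix fixing the product of the dominant extremal vectors. It satisfies the symmetry relation, and its value at $t=0$ is the identity because $L_i$ is real. For $i<j$, choose $\sigma_{L_i,L_j}$ of order $e_{ij}$ and put $\sigma_{L_j,L_i}(t)=\sigma_{L_i,L_j}(-t)^{-1}$. This has order $-e_{ij}-\mathfrak d(L_i,L_j)=e_{ji}$.

For simple $X,Y$, the operator $\sigma_{Y,X}(-t)\sigma_{X,Y}(t)$ is a scalar. This scalar is multiplicative under tensor products and passes to quotients, so it is inverted by $\mathscr D$. It equals $1$ on the $L_i$, hence everywhere by (C). ∎

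For a frame, (1.2) and (3.1) give
$$\omega_\sigma(\alpha,\beta)=\langle\alpha,\beta\rangle-\langle\beta,\alpha\rangle.\tag{3.2}$$

A *letter* is a pair $a=(i,k)\in J\times\mathbb Z$, and $k$ is its *level*. Put $L_a=\mathscr D^kL_i$ and $a^\pm=(i,k\pm1)$. Write
$$\sigma_{ab}=\sigma_{L_a,L_b}=t^{o(a,b)}r_{ab}(t),\qquad \operatorname{ord}r_{ab}=0.$$
By (1.2), (1.3), (3.1) and (3.2), the integer $o(a,b)$ does not depend on the frame, and
$$r_{ba}(-t)\,r_{ab}(t)=\pm t^{\mathfrak d(L_a,L_b)}\tag{3.3}$$
with a sign independent of the frame.

**Lemma 3.4.** *For every letter $a$ we have $\sigma_{aa}(0)=\mathrm{id}$ and $\sigma_{aa^+}(0)=\mathrm{coev}\circ\mathrm{ev}$. Moreover, the sequence*
$$0\to L_{a^+}[[v]]\widehat\otimes L_a[[u]]\xrightarrow{\ r_{a^+a}\ }L_a[[u]]\widehat\otimes L_{a^+}[[v]]\xrightarrow{\ \mathrm{ev}\ }\mathbf k[[u,v]]/(u-v)\to0\tag{3.4}$$
*is exact.*

*Proof.* Naturality with respect to $\mathrm{coev}$, together with symmetry, gives
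$$\sigma_{X,\mathscr DY}(t)=(1\otimes1\otimes\mathrm{ev})\,(1\otimes\sigma_{Y,X}(-t)\otimes1)\,(\mathrm{coev}\otimes1\otimes1).\tag{3.5}$$
This partial transposition is bijective. It sends $\mathrm{id}_{L_a\otimes L_a}$ to $\mathrm{coev}\circ\mathrm{ev}$, and sends the latter to $\mathrm{id}_{L_{a^+}\otimes L_{a^+}}$. The first two assertions follow by induction from level $0$ in both directions.

By (3.3), the maps $r_{a^+a}$ and $\sigma_{aa^+}=r_{aa^+}$ compose in either order to $\pm(u-v)$. So $r_{a^+a}$ is injective. An element $x$ lies in its image exactly when $\sigma_{aa^+}(x)$ vanishes at $u=v$, that is, when $\mathrm{ev}(x)=0$. ∎

### 3.2. Coinvariants

For a word $\nu=(\nu_1,\dots,\nu_n)$ of letters, put
$$O_\nu=\mathbf k[[u_1,\dots,u_n]],\qquad\widehat L_\nu=L_{\nu_1}[[u_1]]\widehat\otimes\cdots\widehat\otimes L_{\nu_n}[[u_n]],\qquad C(\nu)=\widehat L_\nu/U_+\widehat L_\nu,$$
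where $U_+$ is the kernel of the counit. Then $C(\nu)$ is a finitely generated $O_\nu$-module. When we permute tensor factors, their variables move with them.

A *pairing* of $\nu$ is a partition $\mathfrak m$ of $\{1,\dots,n\}$ into pairs $p<p'$ with $\nu_{p'}=\nu_p^+$. Let $P_{\mathfrak m}$ be the prime ideal generated by the corresponding differences $u_p-u_{p'}$. Put $O_{\mathfrak m}=O_\nu/P_{\mathfrak m}$, and let $K_{\mathfrak m}$ be its fraction field.

We define an $O_\nu$-linear map $\mathrm{ev}_{\mathfrak m}\colon C(\nu)\to K_{\mathfrak m}$. Use $\sigma$ to reorder the factors until every pair is adjacent, never exchanging the two members of a pair. Then apply $\mathrm{ev}$ to each pair. All the braidings used are defined over $K_{\mathfrak m}$.

By symmetry and the Yang–Baxter equation, the reordering map depends only on the permutation. By naturality with respect to $\mathrm{ev}$, the final order of the pairs does not matter. So $\mathrm{ev}_{\mathfrak m}$ is well defined, and it has two properties.

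- **(E1)** If two adjacent factors are not joined by $\mathfrak m$, then $\mathrm{ev}_{\mathfrak m}\circ\sigma=\mathrm{ev}_{\mathfrak m}$ for the braiding exchanging them.
- **(E2)** If two adjacent factors are joined by $\mathfrak m$, then $\mathrm{ev}_{\mathfrak m}$ can be computed by first applying $\mathrm{ev}$ to them.

Put $\mathcal K(\nu)=\bigoplus_{\mathfrak m}K_{\mathfrak m}$. Call a submodule $\Gamma\subset\mathcal K(\nu)$ *triangular* if the pairings admit a total order with the following property. For each $\mathfrak m$, the elements of $\Gamma$ with no components beyond $\mathfrak m$ project onto a free $O_{\mathfrak m}$-submodule of $K_{\mathfrak m}$ of rank one.

The proof of the next theorem is postponed to Section 5.

**Theorem 3.5.**

1. *The map $(\mathrm{ev}_{\mathfrak m})_{\mathfrak m}\colon C(\nu)\to\mathcal K(\nu)$ is injective, and its image $\Gamma(\nu)$ is triangular.*
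2. *The submodule $\Gamma(\nu)$ does not depend on the frame.*

## 4. Autoequivalences of $\mathscr C$

### 4.1. Extension of functors

**Lemma 4.1.** *Let $\mathcal T,\mathcal T'$ be full additive monoidal subcategories of $\mathscr C$, stable under $\mathscr D^{\pm1}$. Assume that every module is a quotient of an object of $\mathcal T$ and of an object of $\mathcal T'$. Then every monoidal equivalence $\mathcal T\to\mathcal T'$ extends to a monoidal autoequivalence of $\mathscr C$, uniquely up to monoidal isomorphism.*

*Proof.* By duality, every module also embeds in an object of $\mathcal T$. Put $h_M=\operatorname{Hom}(M,-)|_{\mathcal T}$. We claim that $M\mapsto h_M$ is fully faithful.

Let $\eta\colon h_N\to h_M$ be a natural transformation, and choose an exact sequence $0\to N\xrightarrow{j}Z^0\to Z^1$ with $Z^0,Z^1\in\mathcal T$. By naturality, $\eta(j)=j\varphi$ for a unique $\varphi\colon M\to N$. Given $g\colon N\to Z$ with $Z\in\mathcal T$, apply the same argument to the embedding $(j,g)$. This gives $\eta(g)=g\varphi$ and proves the claim.

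Every module is the cokernel of a morphism in $\mathcal T$. So the functors $h_M$ are exactly the kernels of morphisms between representable functors on $\mathcal T$. This describes $\mathscr C$ in terms of $\mathcal T$ alone, so the given equivalence extends to an autoequivalence $\Phi$.

A natural transformation between two exact functors that is given on $\mathcal T$ extends uniquely to $\mathscr C$. One defines it by passing to cokernels. For naturality along $M\to N$, with covers $X\to M$ and $Y\to N$, one covers $X\times_NY$ by an object of $\mathcal T$.

Apply this in each variable to $\Phi(M)\otimes\Phi(N)$ and $\Phi(M\otimes N)$. This extends the monoidal structure. The coherence axioms and the uniqueness assertion follow from the uniqueness of extensions. ∎

### 4.2. Construction of the functors

Let $\mathcal F,\mathcal F'$ be frames, and mark objects attached to $\mathcal F'$ by a prime. By Theorem 3.5, there is a unique $O_\nu$-linear isomorphism $\theta\colon C(\nu)\to C'(\nu)$ commuting with all the $\mathrm{ev}_{\mathfrak m}$.

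**Lemma 4.2.** *The isomorphisms $\theta$ commute with the following maps:*

1. *the map induced by $r_{ab}$ on two adjacent factors;*
2. *the map $\pi\colon C(\nu\mu\nu')\to C(\nu\nu')\widehat\otimes C(\mu)$ induced by $\widehat L_\mu\to C(\mu)$, for words $\nu,\mu,\nu'$;*
3. *the map $C(\nu\nu')\widehat\otimes\mathbf k[[u]]\to C(\nu a^+a\nu')/(u-v)$ induced by $\mathrm{coev}$, where $v,u$ are the variables of the inserted letters.*

*Proof.* (1) Let $\mathfrak m$ be a pairing of the target word. If it does not join the two factors, then $\mathrm{ev}_{\mathfrak m}\circ r_{ab}=t^{-o(a,b)}\mathrm{ev}_{\mathfrak m}$ by (E1), where $t$ is the difference of their variables. If it joins them, the composite is zero by (E2) and (3.4). Neither formula depends on the frame.

(2) By triangularity, the target embeds in $\bigoplus K_{\mathfrak m\sqcup\mathfrak m'}$, where $\mathfrak m$ and $\mathfrak m'$ run over the pairings of $\nu\nu'$ and $\mu$. By (E1) and (E2), $\pi$ is the projection onto these components.

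(3) Take $\mu=(a,a^+)$ in (2), so that $C(\mu)=\mathbf k[[u]]$. The map $\pi$ is surjective. By Lemma 3.4, its composite with the map in (3) is $r_{aa^+}$ modulo $u-v$. Now use (1) and (2). ∎

The module $L_{a^+}^{(n)}$ is a right dual of $L_a^{(n)}$. The evaluation $\mathrm{ev}^{(n)}$ sets $u=v$, applies $\mathrm{ev}$, and takes the coefficient of $u^{n-1}$. The coevaluation is
$$\mathrm{coev}^{(n)}=\frac{u^n-v^n}{u-v}\,\mathrm{coev}.$$

We say that a monoidal autoequivalence $\Phi$ *carries $\mathcal F$ to $\mathcal F'$* if there are isomorphisms $\Phi(L_i^{(n)})\simeq L_i'^{(n)}$, for $i\in J$ and $n\ge1$, that are compatible with:

- multiplication by $u$;
- the projections $L_i^{(n+1)}\to L_i^{(n)}$;
- the maps $r_{ij}$ for all $i,j\in J$.

We also let $\Phi$ act on inverse limits such as $\widehat L_\nu$.

**Lemma 4.3.** *If $\Phi$ carries $\mathcal F$ to $\mathcal F'$, then these isomorphisms extend to all letters $a$, compatibly with $u$, the projections, $\mathrm{ev}^{(n)}$ and all $r_{ab}$.*

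*Proof.* Uniqueness of duals gives isomorphisms compatible with $\mathrm{ev}^{(n)}$. Transposition fixes multiplication by $u$. It exchanges the projections with the inclusions $u\colon L_a^{(n)}\to L_a^{(n+1)}$, and given multiplication by $u$, each of these maps determines the other. So all of them are preserved.

By (3.5), compatibility with $r_{ab}$ is equivalent to compatibility with $r_{ba^+}$. By (3.3), applied in the inverse limit, it is equivalent to compatibility with $r_{ba}$. These two moves connect every pair of letters to a pair of level $0$. ∎

**Theorem 4.4.** *For any frames $\mathcal F,\mathcal F'$ there is a monoidal autoequivalence $\Phi$ of $\mathscr C$ carrying $\mathcal F$ to $\mathcal F'$, unique up to monoidal isomorphism. In particular, for any two complete duality data with the same Cartan matrix, there is an exact monoidal autoequivalence with $\Phi(\mathscr D^kL_i)\simeq\mathscr D^kL_i'$ for all $i,k$.*

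*Proof.* Let $\mathcal T$ be the additive category generated by the modules
$$X=L_{\nu_1}^{(n_1)}\otimes\dots\otimes L_{\nu_r}^{(n_r)},$$
with objects indexed by these expressions. Define $\mathcal T'$ likewise. If a simple module $S$ is a quotient of $L_{\nu_1}\otimes\dots\otimes L_{\nu_r}$, then $S^{(n)}$ is a quotient of $L_{\nu_1}^{(n)}\otimes\dots\otimes L_{\nu_r}^{(n)}$. By (C) and Theorem 2.3, Lemma 4.1 applies to $\mathcal T$ and $\mathcal T'$.

The space $\operatorname{Hom}(X,\mathbf 1)$ is dual to $C(\nu)/(u_1^{n_1},\dots,u_r^{n_r})$. So $\theta$ gives bijections
$$\operatorname{Hom}(X,\mathbf 1)\to\operatorname{Hom}(X',\mathbf 1).$$
They preserve $\mathrm{ev}^{(n)}$. By Lemma 4.2(2), they commute with the operation $(g,h)\mapsto g\circ(1\otimes h\otimes1)$. By Lemma 4.2(3) and $O_\nu$-linearity, they commute with precomposition by $1\otimes\mathrm{coev}^{(n)}\otimes1$.

Identify $\varphi\colon X\to Y$ with $\varphi^\flat=\mathrm{ev}_Y\circ(\varphi\otimes1)\colon X\otimes\mathscr DY\to\mathbf 1$. We obtain bijections
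$$\Phi\colon\operatorname{Hom}(X,Y)\to\operatorname{Hom}(X',Y').$$
We have
$$\mathrm{id}_Y^\flat=\mathrm{ev}_Y,\qquad(\psi\circ\varphi)^\flat=(\varphi^\flat\otimes\psi^\flat)\circ(1\otimes\mathrm{coev}_Y\otimes1),\qquad(\varphi\otimes\psi)^\flat=\varphi^\flat\circ(1\otimes\psi^\flat\otimes1).$$
The maps $\mathrm{ev}_Y$ and $\mathrm{coev}_Y$ are nested composites of the elementary ones. Hence $\Phi$ is a monoidal equivalence $\mathcal T\to\mathcal T'$, and it extends to $\mathscr C$.

Let $\varphi$ be multiplication by $u$, a projection, or $r_{ij}$. Then $\varphi^\flat$ is a composite of maps from Lemma 4.2(1),(2) with a linear form on power series that does not depend on the frame. So $\Phi$ carries $\mathcal F$ to $\mathcal F'$.

Now let $\Psi$ be another such functor. By Lemma 4.3, it induces $O_\nu$-linear isomorphisms $C(\nu)\to C'(\nu)$ commuting with the $r_{ab}$ and with evaluations. They therefore commute with every $\mathrm{ev}_{\mathfrak m}$, so they equal $\theta$. Thus $\Psi$ and $\Phi$ are monoidally isomorphic on $\mathcal T$, and hence on $\mathscr C$.

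The last assertion follows from Lemma 3.3. ∎

### 4.3. The braid relations

For an integral bilinear form $B$ on $\mathcal W_0$, put
$$\partial B(\alpha,\beta)=t^{B(\beta,\alpha)}(-t)^{-B(\alpha,\beta)}.$$
Multiplication by $\partial B$ preserves symmetric braidings. For a frame $\mathcal F=(\mathbb L,\sigma)$, define
$$\mathscr S_i\mathcal F=(\mathscr S_i\mathbb L,\ \partial B_i\cdot\sigma),\qquad B_i(\alpha,\beta)=\langle\alpha,\alpha_i\rangle(\alpha_i,\beta).$$
Here $\alpha_i$ and $\langle\,,\rangle$ are those of $\mathbb L$.

**Lemma 4.5.** *The pair $\mathscr S_i\mathcal F$ is a frame. If $\Phi$ carries $\mathcal F$ to $\mathcal F'$, then it carries $\mathscr S_i\mathcal F$ to $\mathscr S_i\mathcal F'$.*

*Proof.* The new simple roots are $s_i\alpha_j$. Expanding the reflections gives
$$\operatorname{ord}\partial B_i(\alpha,\beta)=B_i(\beta,\alpha)-B_i(\alpha,\beta)=\langle s_i\alpha,s_i\beta\rangle-\langle\alpha,\beta\rangle.$$
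By (3.2), the new braiding has the form $\omega_\sigma(s_i\alpha,s_i\beta)$. By (3.1), it has the required orders on $\mathscr S_i\mathbb L$.

It remains to show that $\sigma_{M,M}(0)=(-1)^{B_i(\alpha,\alpha)}$ for each member $M$ of $\mathscr S_i\mathbb L$, where $\alpha=\operatorname{wt}M$. For $M=\mathscr DL_i$ we have $B_i(\alpha,\alpha)=2$. For $M=L_j$ with $c_{ij}=0$ we have $B_i(\alpha,\alpha)=0$. Both cases follow from Lemma 3.4.

Let $M=L_i\nabla L_j$ with $c_{ij}=-1$, so that $B_i(\alpha,\alpha)=1+e_{ji}=-e_{ij}$. Put $e=e_{ij}$, and factor $r_{ij}(0)$ as
$$L_i\otimes L_j\xrightarrow{\,p\,}M\xrightarrow{\,\iota\,}L_j\otimes L_i.$$
Multiplicativity and the relations $\sigma_{ii}(0)=\mathrm{id}$, $\sigma_{jj}(0)=\mathrm{id}$ give
$$\sigma_{L_i,M}=t^e\bigl((p\otimes1)(1\otimes\iota)+O(t)\bigr),\qquad\sigma_{M,L_j}=t^e\bigl((1\otimes p)(\iota\otimes1)+O(t)\bigr).$$
By multiplicativity and symmetry, on $L_i\otimes M\otimes L_j$ we have
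$$\sigma_{M,M}(t)\,(p\otimes1)\,(1\otimes\sigma_{M,L_j}(-t))=(1\otimes p)\,(\sigma_{L_i,M}(t)\otimes1).$$
By (3.1), $\sigma_{M,M}$ has order $0$. Its value at $0$ is a scalar because $M$ is real. The coefficients of $t^e$ give
$$(-1)^e\sigma_{M,M}(0)\,\chi=\chi,\qquad\chi=(p\otimes p)(1\otimes\iota\otimes1).$$

The map $(p\otimes1)(1\otimes\iota)$ is non-zero by §1.1. It is bijective, since $L_i\otimes M$ is simple by (1.3) for $\mathscr S_i\mathbb L$. Hence $\chi\ne0$ and $\sigma_{M,M}(0)=(-1)^e$, as required.

For the last assertion, note that $M^{(n)}$ is the image of $r_{ij}$ on $(L_i^{(n)}\otimes L_j^{(n)})/(u_1-u_2)$. The braidings involving $M$ are induced from the $\sigma_{ab}$. By Lemma 4.3, $\Phi$ respects these constructions and those for $\mathscr DL_i$. The values of $\partial B_i$ on the new simple roots do not depend on the frame. ∎

**Proposition 4.6.** *The operations $\mathscr S_i$ on frames satisfy the braid relations.*

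*Proof.* We first consider the duality data. Suppose $c_{ij}=0$. Only an index $k$ adjacent to both $i$ and $j$ needs checking. Both orders send $L_k$ to the simple head of $(L_i\otimes L_j)\otimes L_k$.

Suppose $c_{ij}=-1$. By (1.1), successive application of $\mathscr S_i,\mathscr S_j,\mathscr S_i$ gives
$$(L_i,L_j)\mapsto(\mathscr DL_i,L_i\nabla L_j)\mapsto(L_j,\mathscr DL_i\nabla\mathscr DL_j)\mapsto(\mathscr DL_j,\mathscr DL_i).$$
The result is symmetric in $i$ and $j$. Any other index $k$ is adjacent to at most one of $i,j$. If it is adjacent to $i$, the two words give $L_j\nabla(L_i\nabla L_k)$ and $(L_j\nabla L_i)\nabla L_k$. Both are the simple head of $L_j\otimes L_i\otimes L_k$, by §1.3. The case of $j$ is symmetric.

We now consider the braidings. Applying $\mathscr S_{i_1},\mathscr S_{i_2},\dots$ in turn multiplies $\sigma$ by $\partial B$, where
$$B(\alpha,\beta)=\Bigl(\sum_h\langle w_h^{-1}\alpha,\alpha_{i_h}\rangle\,w_h\alpha_{i_h},\ \beta\Bigr),\qquad w_h=s_{i_1}\cdots s_{i_{h-1}}.$$
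If $c_{ij}=0$, the sums for $ij$ and $ji$ agree.

If $c_{ij}=-1$, we may assume $e_{ij}=0$ and $e_{ji}=-1$. Put $x=\langle\alpha,\alpha_i\rangle$, $y=\langle\alpha,\alpha_j\rangle$ and $m=(\alpha,\alpha_j)$. The sums for $iji$ and $jij$ are
$$x\alpha_i+y(\alpha_i+\alpha_j)+(x+m)\alpha_j\qquad\text{and}\qquad y\alpha_j+(x+m)(\alpha_i+\alpha_j)+(y-m)\alpha_i,$$
and these are equal. ∎

**Theorem 4.7.** *Fix a frame $\mathcal F$, and let $T_i$ be the monoidal autoequivalence carrying $\mathcal F$ to $\mathscr S_i\mathcal F$. Then the $T_i$ have all the properties stated in the Main Theorem.*

*Proof.* The formulas for $T_i(\mathscr D^kL_j)$ hold by construction. By Lemma 4.5, the functor $T_{i_1}\cdots T_{i_r}$ carries $\mathcal F$ to $\mathscr S_{i_r}\cdots\mathscr S_{i_1}\mathcal F$. The braid relations now follow from Proposition 4.6 and the uniqueness in Theorem 4.4.

We have $\operatorname{wt}T_i(L_j)=s_i\alpha_j$. By (C), it follows that $\operatorname{wt}T_i(S)=s_i\operatorname{wt}S$ for every simple module $S$. ∎

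**Corollary 4.8.** *For $\alpha\in\mathcal W_0$ and $w$ in the Weyl group, the blocks $\mathscr C_\alpha$ and $\mathscr C_{w\alpha}$ are equivalent. In particular, all blocks containing a fundamental module are equivalent.*

*Proof.* The first assertion follows from Theorem 4.7. The weights of the fundamental modules are the roots ([KKOP22, §3]), and the roots form one orbit. ∎

**Remark 4.9.** In type $A_2^{(1)}$, take $L_1=V(\varpi_1)$ and $L_2=V(\varpi_1)_{q^2}$. The modules $T_1(L_2)=L_1\nabla L_2$ and $T_2(L_1)=L_2\nabla L_1$ have dimensions $3$ and $6$, in some order. So the action does not preserve dimensions.

## 5. Proof of Theorem 3.5

### 5.1. Strategy of the proof

An *inversion* of $\nu$ is a pair $p<p'$ such that $\nu_p$ has smaller level than $\nu_{p'}$. We use induction on the length $n$, and then on the number of inversions. The empty word is trivial. In §5.2 we prove (1) and reduce (2) to a gluing problem. In §5.3 we solve that problem using the following lemma.

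**Lemma 5.1.** *Let $\Gamma,\Gamma'\subset\mathcal K(\nu)$ be triangular. If $\Gamma_P=\Gamma'_P$ for every prime $P$ with $\dim O_\nu/P=n/2-1$, then $\Gamma=\Gamma'$.*

*Proof.* The module $\mathcal K(\nu)/\Gamma$ has a filtration with quotients isomorphic to $K_{\mathfrak m}/O_{\mathfrak m}$. Each $O_{\mathfrak m}$ is regular of dimension $n/2$. So all associated primes of $\mathcal K(\nu)/\Gamma$ have dimension $n/2-1$. The image of $\Gamma'$ in this module vanishes at those primes, so it is zero. By symmetry, $\Gamma=\Gamma'$. ∎

### 5.2. Removing an inversion

Suppose first that $\nu$ is non-empty and has no inversion. Then it has no pairing, and we must show $C(\nu)=0$. By Nakayama's lemma, it suffices to show
$$\operatorname{Hom}(Y\otimes L_a,\mathbf 1)=0,\qquad a=\nu_n,\quad Y=L_{\nu_1}\otimes\dots\otimes L_{\nu_{n-1}}.$$
Otherwise $\mathscr D^{-1}L_a$ is a quotient of $Y$. Every letter of $Y$ has level at least that of $a$. So (1.3) and subadditivity give $\mathfrak d(\mathscr D^{-1}L_a,\mathscr D^{-2}L_a)=0$, which contradicts (1.3).

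If $\nu$ has an inversion, it has one at adjacent positions $p,p+1$. Let $\nu'$ be the word with these two letters exchanged, and put $t=u_{p+1}-u_p$.

If $\nu_{p+1}\ne\nu_p^+$, then $\mathfrak d(L_{\nu_p},L_{\nu_{p+1}})=0$. By (3.3), the map $r_{\nu_{p+1}\nu_p}$ is an isomorphism $\widehat L_{\nu'}\to\widehat L_\nu$. The pairings of $\nu$ and $\nu'$ correspond, and (E1) gives
$$\Gamma(\nu)=t^{-o(\nu_{p+1},\nu_p)}\,\Gamma(\nu').$$
Both assertions follow by induction.

Now let $(\nu_p,\nu_{p+1})=(a,a^+)$, and let $\nu''$ be obtained by deleting these two letters. Lemma 3.4 gives an exact sequence
$$C(\nu')\to C(\nu)\to C(\nu'')\widehat\otimes\mathbf k[[u_p]]\to0.\tag{5.1}$$
Call a pairing of $\nu$ of the *first kind* if it joins $p$ and $p+1$, and of the *second kind* otherwise. Pairings of the first kind correspond to those of $\nu''$, and pairings of the second kind to those of $\nu'$.

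On the image of $C(\nu')$, the maps $\mathrm{ev}_{\mathfrak m}$ of the first kind vanish by (E2) and (3.4). Those of the second kind restrict to $t\cdot\mathrm{ev}_{\mathfrak m}$ by (E1). The maps of the first kind factor through the last term of (5.1), and by induction they are jointly injective on it.

Using induction for $\nu'$ as well, we find that (5.1) is short exact and that $C(\nu)\to\mathcal K(\nu)$ is injective. Moreover,
$$0\to t\,\Gamma(\nu')\to\Gamma(\nu)\to\Gamma(\nu'')\widehat\otimes\mathbf k[[u_p]]\to0\tag{5.2}$$
is exact, where the last map is the projection onto the components of the first kind. Ordering the second kind before the first shows that $\Gamma(\nu)$ is triangular. This proves (1). By induction, the outer terms of (5.2) do not depend on the frame.

### 5.3. Gluing in codimension one

Let $P$ be a prime of $O_\nu$ with $\dim O_\nu/P=n/2-1$. By Lemma 5.1, it suffices to show that $\Gamma(\nu)_P$ does not depend on the frame. If all pairings with $P_{\mathfrak m}\subset P$ are of one kind, this follows from (5.2).

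Otherwise $P\supset P_{\mathfrak m}+P_{\mathfrak m'}$, with $\mathfrak m$ of the first kind and $\mathfrak m'$ of the second. The edges of $\mathfrak m$ and $\mathfrak m'$ form disjoint cycles, where a common edge counts as a cycle. The ideal $P_{\mathfrak m}+P_{\mathfrak m'}$ is prime, of dimension equal to the number of cycles. Hence $P=P_{\mathfrak m}+P_{\mathfrak m'}$, and the two pairings agree outside four positions that include $p$ and $p+1$.

In $\mathfrak m'$, the partner of $p$ is either a later letter $a^+$ or an earlier letter $a^-$. The partner of $p+1$ is either an earlier letter $a$ or a later letter $a^{++}$. These two partners are joined by $\mathfrak m$. Numbering the four positions $1,\dots,4$, we are left with two possibilities, for some letter $b$:

| subword | $\mathfrak m$ | $\mathfrak m'$ |
|---|---|---|
| $(b,b,b^+,b^+)$ | $\{14,23\}$ | $\{13,24\}$ |
| $(b,b^+,b^+,b^{++})$ | $\{12,34\}$ | $\{13,24\}$ |

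In both cases the third way of matching the four positions is not a pairing. So $\mathcal K(\nu)_P=K_{\mathfrak m}\oplus K_{\mathfrak m'}$.

A difference of two variables lies in $P$ only if both belong to the four positions, or both belong to a common pair. All other braidings are invertible at $P$. By (E1), we may therefore assume that the four positions are consecutive and that each common pair is adjacent.

Then $\mathfrak m$ has no crossings. By (E2), $\mathrm{ev}_{\mathfrak m}$ is a composite of evaluations, so it maps $C(\nu)_P$ onto $(O_{\mathfrak m})_P$.

The map $\mathrm{ev}_{\mathfrak m'}$ is obtained by applying $\sigma$ to two adjacent equal letters among the four, and then performing the same evaluations. By Lemma 3.4, this braiding is regular and congruent to the identity modulo $P$. Thus $\mathrm{ev}_{\mathfrak m'}$ takes values in $(O_{\mathfrak m'})_P$ and agrees with $\mathrm{ev}_{\mathfrak m}$ modulo $P$. Therefore
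$$\Gamma(\nu)_P\subset\{(x,x')\in(O_{\mathfrak m})_P\oplus(O_{\mathfrak m'})_P\mid x\equiv x'\bmod P\}=\bigl(O_\nu/(P_{\mathfrak m}\cap P_{\mathfrak m'})\bigr)_P.$$

The right side is a local ring, and $\Gamma(\nu)_P$ is an ideal in it. This ideal contains an element with first component $1$, which is a unit. So equality holds. The right side does not depend on the frame, which completes the proof of Theorem 3.5. ∎
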